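\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\cH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cU}{\mathcal U}
\newcommand{\bR}{\mathbb R}
\newcommand{\var}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{Broken geodesics in the space of K\"ahler metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{32Q15, 32W20, 58C15}

\begin{abstract}
Two cohomologous K\"ahler forms on a compact manifold need not be the ends of a smooth geodesic of Mabuchi's metric, however close they are. We prove that they are always the ends of a broken smooth geodesic, whose length can be taken arbitrarily close to their distance. For nearby forms one corner suffices, which is best possible. On a Riemann surface the number of corners needed for arbitrary pairs is unbounded.
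\end{abstract}
\maketitle

\section{Introduction}

Fix a compact connected K\"ahler manifold $(X,\omega_0)$ of dimension $m\ge1$, and let $\cH$ consist of the real $v\in C^\infty(X)$ such that $\omega_v=\omega_0+i\partial\bar\partial v>0$. The norms $(\int_Xa^2\omega_v^m)^{1/2}$ on $T_v\cH=C^\infty(X)$ define the Riemannian metric of Mabuchi, Semmes, and Donaldson \cite{M,S,D}, whose distance function we denote by $d$. Formally $\cH$ is a symmetric space of nonpositive curvature, and Donaldson asked if a smooth geodesic runs between any two of its points. Lempert and Vivas found that this is not so \cite{LV}. Hu then showed, on a flat torus, that it fails in every $C^\infty$ neighborhood of the flat metric \cite{Hu}.

Thus the smooth geodesics issuing from a point need not cover a neighborhood of it, and it is not clear that one can get from one point of $\cH$ to another along such geodesics at all. We show that one can. By a \emph{broken geodesic} we mean a concatenation of finitely many $C^\infty$ geodesic segments in $\cH$. The points where consecutive segments meet are its \emph{corners}.

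\begin{theorem}\label{global}
For any $\varphi,\psi\in\cH$ and $\eta>0$ there is a broken geodesic from $\varphi$ to $\psi$, of length less than $d(\varphi,\psi)+\eta$.
\end{theorem}

This is a consequence of a sharp local result.

\begin{theorem}\label{local}
There is an integer $K$, independent of $X$, such that every $v\in\cH$ has a $C^K$ neighborhood $\cU\subset\cH$ with the following property. For any $\varphi,\psi\in\cU$ and $\eta>0$ there is a broken geodesic from $\varphi$ to $\psi$ with at most one corner, of length less than $d(\varphi,\psi)+\eta$.
\end{theorem}

By Hu's examples the corner cannot be dispensed with. For distant points no fixed number of corners will do, at least in dimension one:

\begin{theorem}\label{many}
If $m=1$, then for every $n$ there is a $\psi\in\cH$ that cannot be connected to $0$ by a broken geodesic with at most $n$ segments.
\end{theorem}

We have not been able to decide whether the same is true for $m>1$.

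Theorem \ref{local} will be obtained by smoothing geodesics of finite regularity. A geodesic of class $C^k$ is a real $u\in C^k([0,1]\times X)$ such that the forms $\omega_{u(t)}=i\sum g_{\alpha\bar\beta}\,dz_\alpha\wedge d\bar z_\beta$ are positive and
\begin{equation}\label{geo}
\Phi(u):=\ddot u-\sum g^{\alpha\bar\beta}\dot u_\alpha\dot u_{\bar\beta}=0.
\end{equation}
Here $u(t)=u(t,\cdot)$, and dots denote $t$ derivatives.

Given two $C^1$ vector fields $V^1,V^2$ on $X$, with flows $T^1_s,T^2_s$, consider the compositions
\begin{equation}\label{word}
\Psi_s=T^{\nu_L}_{s_L}\circ\dots\circ T^{\nu_1}_{s_1},\qquad s\in\bR^L,\quad \nu_1,\dots,\nu_L\in\{1,2\}.
\end{equation}
We call the pair \emph{transitive} if for every $x\in X$ one of the maps $s\mapsto\Psi_s(x)$ is a submersion at some $s$. (The name is suggested by Sussmann's orbit theorem \cite{Su}.) By compactness this is a $C^1$ open condition. It is unaffected if the fields are multiplied by nonzero constants.

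\begin{theorem}\label{smooth}
There is an absolute constant $l_0$ such that the following holds for all integers $l\ge l_0$.

(a) A geodesic $u$ of class $C^{3l}$ with $u(0)\in\cH$ is a $C^l$ limit of $C^\infty$ geodesics with the same initial point.

(b) Suppose $u^1,u^2$ are two such geodesics, $u^1(1)=u^2(1)=\chi$, and the Hamiltonian vector fields of $\dot u^1(1)$ and $\dot u^2(1)$ with respect to $\omega_\chi$ form a transitive pair. Then the two approximating geodesics can be chosen to have a common terminal point.
\end{theorem}

Part (a) also gives information on geodesics without corners.

\begin{corollary}\label{dense}
Let $\varphi\in\cH$.

(a) For every $l$ there is a neighborhood of $\varphi$ in $\cH$, each point of which is a $C^l$ limit of terminal points of $C^\infty$ geodesics starting at $\varphi$.

(b) The initial velocities of $C^\infty$ geodesics $[0,\var]\to\cH$ starting at $\varphi$, with $\var>0$ arbitrary, are dense in $C^\infty(X)$.
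\end{corollary}

The initial value problem is solvable for real analytic data, see \cite{AT}, but in general not for smooth data \cite{D,RZ}. In the corollary $\omega_\varphi$ need not be analytic.

The closest earlier result is due to Chen, Feldman, and Hu \cite{CFH}, and we will use it. They prove, by a Nash--Moser argument, that for finite $k$ sufficiently close points of $\cH$ are connected by a $C^k$ geodesic. How close they must be depends on $k$, so that no $C^\infty$ geodesic, broken or not, results. Arbitrary points of $\cH$ are connected by a weak geodesic of class $C^{1,1}$ \cite{C,CTW}. This need not be $C^2$ \cite{DL}, and its forms may degenerate \cite{GS,XY}. Pairs with no smooth geodesic exist on every $X$ \cite{Da1}. For a recent survey see \cite{Da2}.

Here is the idea of the proof. The linearization of \eqref{geo} is the Laplacian along the leaves of the Monge--Amp\`ere foliation, and these leaves are strips bounded by Hamiltonian trajectories. The Poisson kernel of a strip decays like $e^{-\pi|s|}$, while high derivatives of a Hamiltonian flow may grow faster than $e^{\pi|s|}$. So the Dirichlet problem has solutions of limited smoothness only. We observe that, modulo boundary values whose solution is as smooth as we like, any boundary value can be moved and averaged along the flow. At a corner two flows are available, and together they average in every direction.

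Several of the tools are borrowed. Compositions of averaging operators are known to be smoothing under rank conditions, see e.g.\ \cite{CNSW}. The iteration is Nash's and Moser's, with an approximate inverse as in \cite{Z}. Lemma \ref{orbits} combines Wilson's disjoint transversals \cite{W} with transport of small cubes as in \cite{K}. Theorem \ref{many} has a real analog in Gambaudo and Ghys's work on products of autonomous area preserving maps \cite{GG}, but our proof is different.

Sections 2 and 3 contain the proof of Theorem \ref{smooth}. In section 4 we deduce the other positive results, and in section 5 we prove Theorem \ref{many}.

\section{The Jacobi equation}

We write $\|\ \|_j$ for the $C^j$ norm on $X$ or on $[0,1]\times X$. We use freely the interpolation inequalities between these norms and the standard tame estimates for products, compositions, inverses, and flows: once a fixed low norm is bounded, high norms enter the estimates linearly. See \cite[Appendix A]{Ho} and \cite[Part II]{Ha}.

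Let $u\in C^4([0,1]\times X)$ have positive forms $\omega_{u(t)}$; it need not solve \eqref{geo}. Introduce the vector fields
\[
Z=\sum g^{\alpha\bar\beta}\dot u_{\bar\beta}\,\partial_\alpha,\qquad
Y=\sum g^{\alpha\bar\beta}\Phi(u)_{\bar\beta}\,\partial_\alpha,\qquad
D=\partial_t-\Re Z,\qquad V=\Im Z.
\]
The integral curves of $D$ are of the form $t\mapsto(t,F_t(x))$, with diffeomorphisms $F_t$ of $X$. We can normalize either $F_0$ or $F_1$ to be the identity. The following computation goes back in essence to \cite{S,D}.

\begin{proposition}\label{lin}
We have $D\dot u=\Phi(u)$ and
\begin{equation}\label{jac}
\Phi'(u)=D^2+V^2+\Re Y,\qquad [D,V]=\Im Y.
\end{equation}
The field $V(t)$ is the Hamiltonian field of $\dot u(t)/2$ with respect to $\omega_{u(t)}$, and $F_t^*\omega_{u(t)}$ is independent of $t$.
\end{proposition}

\begin{proof}
The first formula is immediate. Differentiating \eqref{geo} gives
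\[
\Phi'(u)w=\ddot w-Z\dot w-\bar Z\dot w+\sum Z^\alpha\overline{Z^\beta}\,w_{\alpha\bar\beta}.
\]
Apply $\partial_t-\bar Z$ to $\sum_\alpha g_{\alpha\bar\beta}Z^\alpha=\dot u_{\bar\beta}$, and compare the result with the $\bar z_\beta$ derivative of $\Phi(u)$. Since $\partial_{\bar\gamma}g_{\alpha\bar\beta}=\partial_{\bar\beta}g_{\alpha\bar\gamma}$, we find $(\partial_t-\bar Z)Z^\alpha=Y^\alpha$. Hence
\[
D^2+V^2-i[D,V]=(\partial_t-\bar Z)(\partial_t-Z)=\Phi'(u)-Y,
\]
whose real and imaginary parts are \eqref{jac}. Finally, the contraction of $\omega_{u(t)}$ with $Z$ is $i\bar\partial\dot u$. Therefore its contraction with $V$ is $d\dot u(t)/2$, and its Lie derivative along $\Re Z$ is $i\partial\bar\partial\dot u=\partial_t\omega_{u(t)}$.
\end{proof}

For a geodesic, then, pulling back by $F_t$ turns $\Phi'(u)$ into $\partial_t^2+V^2$, with $V$ independent of $t$. In the rest of this section we study this operator for an arbitrary smooth real vector field $V$ on $X$, with flow $T_s$. We assume $\|V\|_1\le M$. Constants may depend on $M$ and on the order of differentiation, but not otherwise on $V$. Set
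\[
[h]_j=\|h\|_j+\|V\|_{j+1}\|h\|_0.
\]
By interpolation, $[Vh]_j\le C[h]_{j+1}$, and likewise with $\partial_t$ in place of $V$. Furthermore
\begin{equation}\label{flow}
[h\circ T_s]_j\le Ce^{\lambda_j|s|}[h]_j
\end{equation}
with constants $\lambda_0\le\lambda_1\le\dots$. Indeed, $h_s=h\circ T_s$ solves $\partial_sh_s=Vh_s$. If $E$ is a fixed differential operator of order at most $j$, then $\|[E,V]h_s\|_0\le C[h_s]_j$ by interpolation, and \eqref{flow} follows from Gronwall's inequality.

Write $\hat\kappa(\xi)=\int\kappa(s)e^{-is\xi}ds$. Suppose $b$ is holomorphic near the strip $|\Im\xi|\le\Lambda$, and $|b(\xi)|\le C(1+|\xi|)^2$ on this strip. Shifting the contour in the inversion formula shows that $b(\xi)=(4\Lambda^2+\xi^2)^2\hat\kappa(\xi)$ with $|\kappa(s)|\le Ce^{-\Lambda|s|}$. For $h\in C^\infty(X)$ define
\[
b_Vh=\int_\bR\kappa(s)\,\{(4\Lambda^2-V^2)^2h\}\circ T_{-s}\,ds .
\]
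In other words, we apply the Fourier multiplier $b$ to the function $s\mapsto h(T_sx)$, and evaluate at $s=0$. So $b_V$ does not depend on the choice of $\Lambda$, $1_V$ is the identity, and $(\xi^2b)_V=-V^2b_V$ if $b$ is bounded. By \eqref{flow}, $b_Vh\in C^j(X)$ and
\begin{equation}\label{mult}
[b_Vh]_j\le C[h]_{j+4},\qquad\text{provided }\lambda_j<\Lambda .
\end{equation}
If $b$ depends on a parameter $t$, and its $t$ derivatives obey the same bound as $b$, we can differentiate under the integral sign. All our multipliers will satisfy $b(-\xi)=\overline{b(\xi)}$ on $\bR$, so that $b_V$ is a real operator.

With a boundary condition at one end only, smooth solutions always exist.

\begin{proposition}\label{oneside}
For $f\in C^\infty([0,1]\times X)$ there is a $w\in C^\infty([0,1]\times X)$ such that
\[
\ddot w+V^2w=f,\qquad w(0)=0,\qquad [w]_j\le C[f]_{j+4}\quad(j=0,1,\dots).
\]
\end{proposition}

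\begin{proof}
The entire function $\tau(\xi)=2\pi^{-1/2}\int_0^\xi e^{-\zeta^2}d\zeta$ is $\pm1+O(e^{-(\Re\xi)^2})$ as $\Re\xi\to\pm\infty$ in any horizontal strip. Put
\[
p(t,\xi)=\cosh t\xi-\tau(\xi)\sinh t\xi,\qquad q(t,\xi)=\xi^{-1}\sinh t\xi.
\]
Both are entire in $\xi$ and solve $\ddot y=\xi^2y$, and $\dot qp-\dot pq=1$. In any horizontal strip, for $0\le t\le1$ and $i=0,1,2$,
\[
|\partial_t^ip|\le C(1+|\xi|)^ie^{-t|\Re\xi|},\qquad |\partial_t^iq|\le C(1+|\xi|)^ie^{t|\Re\xi|}.
\]
Hence we can define
\[
w(t)=-\int_0^t\bigl(p(t)q(t')\bigr)_Vf(t')\,dt'-\int_t^1\bigl(q(t)p(t')\bigr)_Vf(t')\,dt'.
\]
Then $w(0)=0$, and two differentiations give $\ddot w=f-V^2w$. As $\Lambda$ is arbitrary here, \eqref{mult} bounds $[w(t)]_j$ and $[\dot w(t)]_j$ by $C[f]_{j+4}$ for every $j$. The equation then expresses the higher $t$ derivatives in terms of these and $f$, each $\partial_t^2$ being traded for $V^2$. This proves smoothness and the estimate.
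\end{proof}

Next we ask which values at $t=1$ can be prescribed. Fix $k\ge2$ and a positive integer $J$ with $J\pi\ge\lambda_k$. Call a real $\sigma\in C_0^\infty(\bR)$ \emph{admissible} if
\[
\int\sigma(s)e^{n\pi s}ds=1\qquad\text{for }n=\pm1,\dots,\pm J,
\]
and let
\[
A_\sigma h=\hat\sigma_Vh=\int\sigma(s)\,h\circ T_{-s}\,ds.
\]

\begin{proposition}\label{key}
(a) If $\sigma$ is admissible and $h\in C^\infty(X)$, there is a $w\in C^k([0,1]\times X)$ such that
\[
\ddot w+V^2w=0,\qquad w(0)=0,\qquad w(1)=h-A_\sigma h,
\]
and $[w]_j\le C_\sigma[h]_{j+4}$ for $j\le k$.

(b) Every open interval contains the support of an admissible $\sigma$.

(c) There are admissible $\sigma$ of arbitrarily small $L^1$ norm.
\end{proposition}

\begin{proof}
(a) Admissibility means $\hat\sigma(in\pi)=1$ for $0<|n|\le J$. Therefore
\[
b(t,\xi)=(1-\hat\sigma(\xi))\,\frac{\sinh t\xi}{\sinh\xi}
\]
has only removable singularities in the strip $|\Im\xi|\le(J+1/2)\pi$, and there $|\partial_t^ib|\le C(1+|\xi|)^i$ for $0\le t\le1$. Take $w(t)=b(t)_Vh$. The estimate follows from \eqref{mult} and the equation, as before.

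(b) The functions $e^{n\pi s}$ are linearly independent on any interval $I$. So there are $\beta_n\in C_0^\infty(I)$ with $\int\beta_n(s)e^{n'\pi s}ds=\delta_{nn'}$ for $0<|n|,|n'|\le J$. Their sum is admissible.

(c) For $\rho>0$ the function $\sum_ne^{-|n|\pi\rho}\beta_n(s-\rho\operatorname{sgn}n)$ is also admissible, and its $L^1$ norm is $O(e^{-\pi\rho})$.
\end{proof}

\section{The proof of Theorem \ref{smooth}}

The heart of the matter is that, for a transitive pair, the boundary values in Proposition \ref{key} span all smooth functions.

\begin{lemma}\label{span}
Fix $J$ and a transitive pair of $C^2$ vector fields. There are finitely many admissible $\sigma_i$ and indices $\nu(i)\in\{1,2\}$ with the following property. Let $V^1,V^2$ be smooth and sufficiently $C^2$ close to the given pair, and let $A_i$ be the operator $A_{\sigma_i}$ formed with $V^{\nu(i)}$. Then every $g\in C^\infty(X)$ can be written
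\[
g=\sum_i(h_i-A_ih_i),\qquad h_i\in C^\infty(X),\qquad \|h_i\|_j\le C_j(\|g\|_j+B_j\|g\|_0)
\]
for all $j$. Here $B_j=1+\|V^1\|_{j+2}+\|V^2\|_{j+2}$, and $C_j$ is independent of $V^1,V^2$, and $g$.
\end{lemma}

\begin{proof}
Cover $X$ by finitely many open sets $O$ such that for each there are a composition \eqref{word} and a compact box $I=I_1\times\dots\times I_L\subset\bR^L$ on which $s\mapsto\Psi_s(x)$ is a submersion for all $x\in\overline O$. This remains true, uniformly, for nearby pairs. Choose a subordinate partition of unity $\rho_O$.

Fix $O$. For $n=1,\dots,L$ choose an admissible $\sigma^{(n)}$ supported in the interior of $I_n$, and let $A^{(n)}$ be the corresponding operator for $V^{\nu_n}$. Writing $\sigma(s)=\prod\sigma^{(n)}(s_n)$ and $G(y,s)=\Psi_s^{-1}(y)$, set
\[
R_Oh=A^{(L)}\cdots A^{(1)}(\rho_Oh)=\int_I\sigma(s)\,(\rho_Oh)\circ G(\cdot,s)\,ds .
\]
We claim that
\begin{equation}\label{sm}
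\|R_Oh\|_j\le C_jB_j\|h\|_0 .
\end{equation}
Differentiating $\Psi_s(G(y,s))=y$ shows that $\partial G/\partial s$ is surjective wherever $G\in\overline O$. Let $E$ be a fixed smooth vector field in the variable $y$. Using the right inverse $P^*(PP^*)^{-1}$ of $P=\partial G/\partial s$, and a cutoff function of $G$, we find a smooth $c\colon X\times I\to\bR^L$ with $EG=c\cdot\partial_sG$ near the set where $G\in\operatorname{supp}\rho_O$, and with $\|c\|_j\le C_jB_j$. For any amplitude $a(y,s)$ that vanishes near $X\times\partial I$, integration by parts gives
\[
E\int_Ia\,(\rho_Oh)\circ G\,ds=\int_I\{Ea-\operatorname{div}_s(ac)\}\,(\rho_Oh)\circ G\,ds .
\]
Start with $a=\sigma$ and use this $j$ times. In each term of the resulting amplitude the factors $c$ carry at most $j$ derivatives in all. By interpolation the amplitude is bounded by $C_jB_j$, and \eqref{sm} follows.

By Proposition \ref{key}(c) there is one more admissible function, with operator $A^{(0)}$ for $V^1$, such that
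\[
R=A^{(0)}\sum_OR_O\qquad\text{satisfies}\qquad\|Rh\|_0\le\tfrac12\|h\|_0 .
\]
By \eqref{flow}, $R$ also satisfies \eqref{sm}. Given $g$, the series $h=g+Rg+R^2g+\cdots$ therefore converges in $C^\infty$, and $\|h\|_j\le\|g\|_j+C_jB_j\|g\|_0$. Now
\[
g=h-Rh=\sum_O\bigl(\rho_Oh-A^{(0)}A^{(L)}\cdots A^{(1)}(\rho_Oh)\bigr).
\]
Each summand telescopes into terms $h_i-A_ih_i$, where $h_i$ is $\rho_Oh$ with some of the operators applied to it. By \eqref{flow} these $h_i$ satisfy the required estimate.
\end{proof}

We treat the two parts of Theorem \ref{smooth} together. From now on $u,w$, etc.\ denote single functions on $[0,1]\times X$ in case (a) and pairs of functions in case (b), and $\Phi$ acts on each component. The given geodesic, or pair of geodesics, is called $u_*$. A \emph{variation} is a $w$ with $w(0)=0$ that in case (b) also satisfies $w^1(1)=w^2(1)$. Let $\cA$ be the set of $u$ such that $u-u_*$ is a variation. It contains the smooth element $\bar u(t)=(1-t)u_*(0)$.

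\begin{lemma}\label{newton}
There is an absolute constant $r\ge3$ with the following property. If $u_*\in C^r$ and $k\ge2$, there are $\delta,C>0$ such that for every smooth $u\in\cA$ with $\|u-u_*\|_r<\delta$ there is a variation $w\in C^k$ satisfying
\begin{gather}
\|w\|_j\le C(1+\|u\|_{j+r})\qquad(j\le k),\label{high}\\
\|w\|_2\le C\|\Phi(u)\|_r,\qquad\|\Phi(u)+\Phi'(u)w\|_0\le C\|\Phi(u)\|_r^2.\label{low}
\end{gather}
\end{lemma}

\begin{proof}
For each component $u^\nu$ normalize $F_1$ to be the identity, put $F(t,x)=(t,F_t(x))$, and let $V^\nu=V(1)$. The $C^j$ norms of $V^\nu$, $F$, $F^{-1}$, and $\Phi(u)$ are at most $C_j(1+\|u\|_{j+2})$. In particular $M$, and hence $J$, can be chosen independently of $u$. Proposition \ref{oneside} gives smooth solutions of
\begin{equation}\label{model}
\bigl(\partial_t^2+(V^\nu)^2\bigr)\tilde w^\nu=-\Phi(u^\nu)\circ F,\qquad \tilde w^\nu(0)=0.
\end{equation}
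In case (b), apply Lemma \ref{span} to $g=\tilde w^2(1)-\tilde w^1(1)$. Grouping the terms according to $\nu(i)$, write $g=g^1-g^2$. By Proposition \ref{key}(a) we can add to $\tilde w^\nu$ a $C^k$ solution of the homogeneous equation with boundary values $0$ and $g^\nu$. After this \eqref{model} still holds, and $\tilde w^1(1)=\tilde w^2(1)$. So in either case $w=\tilde w\circ F^{-1}$ is a variation of class $C^k$.

We have passed from $f=\Phi(u)$ to $w$ in at most five linear steps, each with a tame estimate in which the loss of derivatives is an absolute constant. The last step, composition with $F^{-1}$, loses no derivative of $\tilde w$. Hence there is an absolute constant $r_0\ge1$ such that
\[
\|w\|_j\le C(\|f\|_{j+r_0}+\|u\|_{j+r_0}\|f\|_{r_0})\qquad(j\le k),
\]
as long as $u$ is close to $u_*$ in $C^{r_0}$. With $r=r_0+2$ this gives \eqref{high} and the first half of \eqref{low}.

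By \eqref{jac}, $\partial_t\bigl(F_t^*V(t)\bigr)=F_t^*\Im Y$, so that $\|F_t^*V(t)-V^\nu\|_1\le C\|\Phi(u)\|_2$. Comparing \eqref{jac} with \eqref{model} we obtain $\|\Phi(u)+\Phi'(u)w\|_0\le C\|\Phi(u)\|_2\|w\|_2$, which completes the proof.
\end{proof}

We will need smoothing operators $S_\theta$, $\theta\ge1$, that send variations to smooth variations and satisfy
\[
\|S_\theta w\|_{j'}\le C\theta^{j'-j}\|w\|_j,\qquad \|w-S_\theta w\|_j\le C\theta^{j-j'}\|w\|_{j'}\qquad(j\le j').
\]
If $S'_\theta$ and $S''_\theta$ are the usual operators with these estimates on $X$ and on $[0,1]\times X$, we can take, on each component,
\[
S_\theta w=S''_\theta w-(1-t)(S''_\theta w)(0)+t\{S'_\theta(w(1))-(S''_\theta w)(1)\}.
\]

\begin{proof}[Proof of Theorem \ref{smooth}]
Let $l_0=8r$. We first prove a weaker statement.

\smallskip
$(*)$ \emph{If $l'\ge l\ge l_0$, $u_*\in C^{3l}$, and $\var>0$, then $\Phi(u)=0$ has a solution $u\in\cA$ of class $C^{l'}$ with $\|u-u_*\|_l\le\var$.}
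\smallskip

Apply Lemma \ref{newton} with $k=2l'$; we may assume $\var<\delta$. The smooth elements $u_0=\bar u+S_\tau(u_*-\bar u)$ of $\cA$ are bounded in $C^{3l}$, and tend to $u_*$ in $C^l$ as $\tau\to\infty$. Below we fix a large $\theta_0$, and the constants $C$ are independent of $\theta_0$, $\tau$, and $n$. Once $\theta_0$ is fixed, we choose $\tau$ so that $\|u_0-u_*\|_l<\var/2$ and $\|\Phi(u_0)\|_0\le\theta_0^{-8r}$. Define
\[
\theta_{n+1}=\theta_n^{3/2},\qquad u_{n+1}=u_n+S_{\theta_n}w_n,
\]
where $w_n$ is the variation that the lemma associates with $u_n$. We show by induction that
\begin{equation}\label{ind}
\|u_n-u_*\|_l<\var,\qquad\|\Phi(u_n)\|_0\le\theta_n^{-8r}.
\end{equation}

Assume this up to $n$, and put $N_i(j)=1+\|u_i\|_j$. For $r\le j\le k+r$ and $i\le n$, \eqref{high} gives $N_{i+1}(j)\le C\theta_i^rN_i(j)$. Since $\theta_0\cdots\theta_{n-1}\le\theta_n^2$, and $C^n\le\theta_n$ if $\theta_0$ is large, it follows that
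\begin{equation}\label{grow}
N_n(j)\le\theta_n^{2r+1}N_0(j),\qquad\|w_n\|_{j-r}\le C\theta_n^{2r+1}N_0(j).
\end{equation}
Recall that $N_0(j)\le C$ for $j\le3l$. By interpolation,
\[
\|\Phi(u_n)\|_r\le C\|\Phi(u_n)\|_0^{7/8}N_n(8r+2)^{1/8}\le C\theta_n^{-13r/2},
\]
and by \eqref{low} the same bound holds for $\|w_n\|_2$. Interpolating between this and \eqref{grow} gives
\begin{equation}\label{step}
\|w_n\|_j\le C\theta_n^{-r}N_0(2j+r)^{1/2}\qquad(j\le l').
\end{equation}
With $j=l$ we get $\|u_{n+1}-u_0\|_l\le C\sum_i\theta_i^{-r}<\var/2$, if $\theta_0$ is large. Next, Taylor's formula, \eqref{low}, and \eqref{grow} give
\begin{align*}
\|\Phi(u_{n+1})\|_0&\le\|\Phi(u_n)+\Phi'(u_n)w_n\|_0+C\|w_n-S_{\theta_n}w_n\|_2+C\|w_n\|_2^2\\
&\le C\theta_n^{-13r}+C\theta_n^{2-16r}\|w_n\|_{16r}\le C\theta_n^{-13r}.
\end{align*}
For large $\theta_0$ this is at most $\theta_n^{-12r}=\theta_{n+1}^{-8r}$, and \eqref{ind} is proved. By \eqref{step} with $j=l'$, the $u_n$ converge in $C^{l'}$. Their limit is the solution sought in $(*)$.

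Now apply $(*)$ repeatedly, starting with $u^{(0)}=u_*$. We obtain solutions $u^{(i)}\in\cA$ of class $C^{3(l+i)}$ with
\[
\|u^{(i+1)}-u^{(i)}\|_{l+i}\le2^{-i-1}\var.
\]
If $\var$ is small, all of them are so close to $u_*$ that their forms are uniformly positive and, in case (b), their terminal Hamiltonian fields form a transitive pair. So the process continues indefinitely. Its limit is a $C^\infty$ solution in $\cA$, within $\var$ of $u_*$ in $C^l$.
\end{proof}

\section{The proofs of Theorems \ref{global} and \ref{local}}

To use Theorem \ref{smooth} we must produce transitive pairs. The difficulty is that $\psi-\varphi$ may vanish outside a small set, and then so may one of the two vector fields. In the next two lemmas $X$ carries a fixed smooth symplectic form.

\begin{lemma}\label{orbits}
If $U\subset X$ is open and nonempty, there is an $a\in C^\infty(X)$ all of whose Hamiltonian orbits meet $U$.
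\end{lemma}

\begin{proof}
The compactly supported symplectomorphisms of a connected symplectic manifold act transitively on $n$-tuples of distinct points \cite{B}. Hence there is a Morse function $a_0$ whose critical points lie in an open $W\Subset U$. We will construct a symplectomorphism $\Theta$ that maps some point of each orbit of $a_0$ into $U$. Then $a=a_0\circ\Theta^{-1}$ will do.

Near a noncritical point there are Darboux coordinates in which the Hamiltonian field of $a_0$ is $\partial/\partial x_1$. By a \emph{plate} we mean a set $\{c\}\times Q$ in such a chart, with $Q$ a closed cube in the other $2m-1$ coordinates. There are finitely many disjoint plates, as small as we please, that meet every orbit which misses $W$. To see this, cover $X\setminus W$ by finitely many closed coordinate boxes and treat them in turn. Each $x_1$-segment of the current box meets the plates already chosen in a finite set, by transversality. So we can center a small plate on the segment, disjoint from the earlier ones. Finitely many of these new plates meet all segments of the box, and a slight shift in $x_1$ puts them in distinct hyperplanes.

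Let $C$ be the union of $\overline W$ and the plates that meet $\overline W$. If the plates are small, $C$ is a compact subset of $U$. Every component of $X\setminus C$ has boundary points in $C$, and so meets $U$. Therefore there is a symplectomorphism $\Theta_2$, supported in $X\setminus C$, that sends the centers of the remaining plates into $U$. Choose disjoint neighborhoods of these plates in $X\setminus C$.

Consider one of them, $P=\{c\}\times Q$. Cut $Q$ into equal small cubes $Q_i$, and choose distinct $c_i$ close to $c$. Every orbit that meets $P$ meets one of the plates $P_i=\{c_i\}\times Q_i$. Translate $P_i$ along a straight line to the middle of $\{c_i\}\times Q$. If the $Q_i$ and the $c_i-c$ are small enough, it lands in $\Theta_2^{-1}(U)$. Translations are Hamiltonian flows, and the sets swept out lie in distinct hyperplanes. So we can cut off the Hamiltonians to have disjoint supports in the chosen neighborhood of $P$. Doing this for all $P$ gives a symplectomorphism $\Theta_1$ that fixes $C$ pointwise and maps every $P_i$ into $\Theta_2^{-1}(U)$. Take $\Theta=\Theta_2\circ\Theta_1$.
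\end{proof}

\begin{lemma}\label{partner}
If $b\in C^3(X)$ is not constant, there is an $a\in C^\infty(X)$ such that the Hamiltonian fields of $a$ and $b$ form a transitive pair.
\end{lemma}

\begin{proof}
Denote the flows by $T^a_s,T^b_s$. About a point where $db\ne0$ choose a coordinate ball $U$, and times $s_1,\dots,s_{4m}$, so that the sets $T^b_{s_i}(\overline U)$ are disjoint. Let $a$ be as in Lemma \ref{orbits}. By compactness, the conclusion of that lemma survives $C^2$ small perturbations of $a$.

The differentials $d(a\circ T^b_{s_i})(y)$ are the columns of a $2m\times4m$ matrix $\Gamma(y)$, a $C^1$ function of $y\in\overline U$. Changing $a$ slightly near each $T^b_{s_i}(\overline U)$, we can add to $\Gamma$ any small constant matrix $\Gamma_0$. The matrices of rank less than $2m$ form a finite union of manifolds of codimension at least $2m+1>\dim_\bR U$. Hence for almost all $\Gamma_0$ the matrix $\Gamma(y)+\Gamma_0$ has rank $2m$ for all $y\in\overline U$. After such a change, and approximation by a smooth function, we may assume that $\Gamma$ itself has this property.

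Given $x\in X$, choose $\tau_0$ with $y=T^a_{\tau_0}(x)\in U$. Then apply to $y$ the maps $T^b_{-s_i}\circ T^a_{\tau_i}\circ T^b_{s_i}$ for $i=1,\dots,4m$ in succession. At $\tau_1=\dots=\tau_{4m}=0$, the $\tau_i$ derivative of the result is the Hamiltonian field of $a\circ T^b_{s_i}$ at $y$. These vectors span $T_yX$.
\end{proof}

We use the following form of \cite[Theorem 1.8]{CFH}. For $v\in\cH$ and $k\ge4$ there are $\delta,C>0$ such that any $\varphi,\psi\in\cH$ within $\delta$ of $v$ in $C^{k+1}$ are the ends of a $C^k$ geodesic $u$, and
\begin{equation}\label{cfh}
\|u-v\|_k\le C(\|\varphi-v\|_{k+1}+\|\psi-v\|_{k+1}).
\end{equation}
We also use two standard facts, see \cite{C,Da2}. The length of such a geodesic is the distance between its ends. Moreover, two such geodesics differ in the sup norm by no more than their ends do.

In particular, take $v=\varphi$ and $\psi=\varphi+\var a$, with $a\in C^\infty(X)$ and $\var\to0$. By \eqref{cfh} and \eqref{geo}, $\|\ddot u\|_{k-2}=O(\var^2)$, whence
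\begin{equation}\label{short}
\|\dot u-\var a\|_{k-2}=O(\var^2).
\end{equation}

\begin{proof}[Proof of Theorem \ref{local}]
Let $k=3l_0$ and $K=k+1$, and let $\cU$ be the open $C^K$ ball of radius $\delta$ about $v$ in $\cH$. Given $\varphi,\psi\in\cU$, let $u$ be the $C^k$ geodesic from $\psi$ to $\varphi$, and $b=\dot u(1)$. If $b$ is constant, then so is $\dot u$, because $D\dot u=0$. In this case $u$ itself is smooth.

Otherwise choose $a$ by Lemma \ref{partner}, for the form $\omega_\varphi$, and put $\chi=\varphi+\var a$. For small $\var>0$ there are $C^k$ geodesics $u^1$ from $\varphi$ to $\chi$ and $u^2$ from $\psi$ to $\chi$. As $\var\to0$, $\dot u^1(1)/\var\to a$ in $C^{k-2}$ by \eqref{short}. Also $u^2\to u$ uniformly, hence in $C^{k-1}$, since by \eqref{cfh} it stays bounded in $C^k$. So for small $\var$ the Hamiltonian fields of $\dot u^1(1)$ and $\dot u^2(1)$ with respect to $\omega_\chi$ form a transitive pair, and the lengths of $u^1$ and $u^2$ add up to less than $d(\varphi,\psi)+\eta$.

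Theorem \ref{smooth}(b) now gives $C^\infty$ geodesics from $\varphi$ and from $\psi$ that end at the same point. As length is continuous in the $C^2$ topology, their total length can be kept below $d(\varphi,\psi)+\eta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{global}]
Take a smooth path from $\varphi$ to $\psi$ of length less than $d(\varphi,\psi)+\eta/2$. Subdivide it by points $v_0,\dots,v_n$ so that any two consecutive ones lie in a common neighborhood $\cU$. Then $\sum d(v_{i-1},v_i)<d(\varphi,\psi)+\eta/2$. Apply Theorem \ref{local} to each pair $v_{i-1},v_i$, with $\eta/(2n)$ in place of $\eta$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{dense}]
Let $l\ge l_0$. Part (a) follows from the theorem of \cite{CFH} with $k=3l$, and Theorem \ref{smooth}(a). For (b), take $a\in C^\infty(X)$, and approximate the $C^{3l}$ geodesic from $\varphi$ to $\varphi+\var a$ within $\var^2$ in $C^l$ by a smooth geodesic $u$ starting at $\varphi$. By \eqref{short}, the geodesic $t\mapsto u(t/\var)$ has initial velocity $a+O(\var)$ in $C^{l-1}$. Since $l$ was arbitrary, (b) follows.
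\end{proof}

\section{The number of corners}

In this section $m=1$, and areas are normalized so that $X$ has area $1$. A geodesic transports area by the maps $F_t$. We will see that, at each fork of a tree of nested discs, it can carry a substantial amount of area out through one branch only.

Let $u$ be a smooth geodesic, with $F_0$ the identity. Put $H=\dot u(0)$, and let $T_s$ be the flow of $V(0)$. By Proposition \ref{lin}, $\dot u(t)\circ F_t=H$, $F_t^*V(t)=V(0)$, and $F_t^*\omega_{u(t)}=\omega_{u(0)}$. In particular the critical points of $H$ are fixed by all $F_t$.

A \emph{contour} is a component $\gamma$ of a regular level set of $H$. It is a closed orbit of $T_s$, which orients it. If $x\in\gamma$, the map $f(t,s)=F_t(T_sx)$ has $\partial_tf=-\Re Z$ and $\partial_sf=\Im Z$, and so is a holomorphic function of $t+is$. It is injective modulo the period of $\gamma$. Indeed, $\dot u(t,f(t,s))$ is constant, while for $y=f(t,s)$ the function $\dot u(\cdot,y)$ is nondecreasing, with positive derivative at $t$, by \eqref{geo}.

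A \emph{neck} is an annulus $N=\{\rho<|z-c|<\rho e^\Lambda\}$ in a fixed coordinate disc of $X$. With it we associate the discs
\[
\Delta^-=\{|z-c|\le\rho\},\qquad\Delta^+=\{|z-c|<\rho e^\Lambda\}.
\]
We say that a contour $\gamma$ \emph{passes} $N$ if for some $t$ the curve $F_t(\gamma)$ lies in $N$ and has winding number $+1$ about $c$.

\begin{proposition}\label{neck}
(a) If $\gamma$ passes $N$, then $\gamma$ bounds a disc $D_\gamma$ on its left, and $D_\gamma\subset\Delta^+$, $F_1(D_\gamma)\supset\Delta^-$.

(b) Let $\Lambda>16\pi$. The points $x\in\Delta^-$ such that $F_1(x)\notin\Delta^+$, and $x$ is not on a contour that passes $N$, have $\omega_{u(0)}$-area at most $C/\Lambda$. Here $C$ is an absolute constant.
\end{proposition}

\begin{proof}
(a) At the time $t$ in the definition, $F_t(\gamma)$ bounds on its left a disc $F_t(D_\gamma)$ that contains $\Delta^-$ and is contained in $\Delta^+$. Since $f$ is holomorphic, the velocity $\partial_tf$ of the boundary of $F_t(D_\gamma)$ points outward at all times. So these discs increase with $t$, which implies (a).

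(b) By Sard's theorem almost every noncritical point lies on a contour, and there the area form is a constant multiple of $dH\wedge ds$. So it suffices to consider one contour that does not pass $N$, and to bound the proportion $\theta$ of its points in question, measured by $ds$. Rescale $t+is$ so that $f$ is defined on $[0,L]\times\bR/2\pi\mathbb Z$.

Let $h\colon X\to[0,\Lambda]$ equal $\log(|z-c|/\rho)$ on $N$, $0$ on $\Delta^-$, and $\Lambda$ outside $\Delta^+$. Put $g=h\circ f$. As $f$ is conformal and injective,
\begin{equation}\label{energy}
\iint|\nabla g|^2\,dt\,ds\le2\pi\Lambda.
\end{equation}
For a proportion $\theta$ of the values $s$ we have $g(0,s)=0$ and $g(L,s)=\Lambda$. If $L\le1$, the Cauchy--Schwarz inequality and \eqref{energy} give $\theta\le1/\Lambda$.

If $L>1$, let $\mu(t)$ be the mean value of $g(t,\cdot)$. The trace inequality on a cylinder of height $1$ gives
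\[
\int|g(t,s)-\mu(t)|^2ds\le C\Lambda\qquad\text{for }t=0,L.
\]
Hence $\theta\le C/\Lambda$, unless $\mu(0)\le\Lambda/4$ and $\mu(L)\ge3\Lambda/4$.

Suppose the latter occurs, and let $E=\{t:\Lambda/4<\mu(t)<3\Lambda/4\}$. The integral over $E$ of the positive part of $\mu'$ is at least $\Lambda/2$. If $t\in E$ and $f(t,\cdot)$ stays in $N$, then by the Cauchy--Riemann equations $\mu'(t)$ is the winding number of this Jordan curve about $c$. It is therefore $0$ or $-1$. For the other $t\in E$, which form a set $E'$, the function $g(t,\cdot)$ oscillates by at least $\Lambda/4$, so that $\int g_s^2\,ds\ge\Lambda^2/(32\pi)$. By \eqref{energy}, $|E'|\le64\pi^2/\Lambda$ and $\int\mu'^2\le\Lambda$. Thus
\[
\Lambda/2\le\int_{E'}|\mu'|\le8\pi,
\]
contrary to our assumption on $\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{many}]
Given $n$, choose $j$ so that $e=n(j+2)$ satisfies $ne\,2^{-j}<1/10$. Then choose $\Lambda>16\pi$ so that $n2^{e+1}C/\Lambda<1/10$, with $C$ from Proposition \ref{neck}. For the binary words $\alpha$ of length at most $e$ choose necks $N_\alpha$, all with this $\Lambda$, such that $\Delta^+_{\alpha0}$ and $\Delta^+_{\alpha1}$ are disjoint subsets of $\Delta^-_\alpha$, and the outermost disc $\Delta^+_\emptyset$ has $\omega_0$-area less than $1/10$.

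On a Riemann surface every positive form of area $1$ is $\omega_\psi$ for some $\psi\in\cH$. Take $\omega_\psi=\omega_0/10+\omega'$, where $\omega'\ge0$ has area $9/10$, shared equally by the $2^e$ discs $\Delta^-_\beta$ with $\beta$ of length $e$.

Suppose a broken geodesic with $n$ segments leads from $\psi$ to $0$. (If there are fewer segments, add constant ones.) For a given segment, call a word $\alpha0$ or $\alpha1$ \emph{open} if some contour of the segment passes both its neck and $N_\alpha$. The two words cannot both be open. For otherwise Proposition \ref{neck}(a) would give disjoint discs $D_\gamma\subset\Delta^+_{\alpha0}$ and $D_{\gamma'}\subset\Delta^+_{\alpha1}$ whose images under the diffeomorphism $F_1$ both contain $\Delta^-_\alpha$.

Let $\beta|k$ be the prefix of $\beta$ of length $k$. Call a word $\beta$ of length $e$ \emph{special} if, for one of the segments, $\beta|k$ is open for $j$ consecutive values of $k$. By what we have just seen, the proportion of special words is at most $ne\,2^{-j}<1/10$.

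For $x_0\in X$ let $x_i$ be the image of $x_{i-1}$ under the map $F_1$ of the $i$-th segment. The map $x_0\mapsto x_i$ carries $\omega_\psi$ to the form at the end of this segment. Discard those $x_0$ for which some $x_{i-1}$ is in the exceptional set of Proposition \ref{neck}(b), for the $i$-th segment and some $N_\alpha$. Also discard those $x_0$ that are not in a disc $\Delta^-_\beta$ with $\beta$ of length $e$ and not special. The discarded set has $\omega_\psi$-area less than $3/10$. On the other hand, $x_n\notin\Delta^+_\emptyset$ on a set of area more than $9/10$. So some $x_0\in\Delta^-_\beta$ is not discarded and has $x_n\notin\Delta^+_\emptyset$.

Let $k_i$ be the largest $k$ such that $x_i\in\Delta^-_{\beta|k}$, and $k_i=-1$ if there is none. Then $k_0=e$ and $k_n=-1$, so that $k_{i-1}-k_i\ge j+2$ for some $i$. For $k_i+2\le k\le k_{i-1}$ we have $x_{i-1}\in\Delta^-_{\beta|k}$ and $x_i\notin\Delta^+_{\beta|k}$. As $x_0$ was not discarded, the contour through $x_{i-1}$ passes all these necks $N_{\beta|k}$. Hence $\beta|k$ is open for $k_i+3\le k\le k_{i-1}$, and $\beta$ is special after all. This contradiction proves the theorem.
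\end{proof}

\end{document}
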